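\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}
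\title[The Littlewood problem modulo a prime]{A Near-Logarithmic Lower Bound for the Littlewood Problem Modulo a Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42A05, 11B30, 43A25}
\keywords{Littlewood--Gowers problem, Wiener norm, frequency lattices, compression, Riesz products}
\begin{document}
\begin{abstract}
Let $w(p,N)$ be the least Wiener norm of the indicator of an $N$-element
subset of $\F_p$. We show that, for every prime $p$ and $16\le N\le p/2$,
\[
 w(p,N)\gg\frac{\log N}{(\log\log N)^2}.
\]
The best earlier exponents of $\log N$ known to us are $1/2$ for dense
sets and $1/4$ for arbitrary sets. The proof compresses the spectrum of a
set of Wiener norm $M$ into a lattice of rank $O(M\log M)$. Each batch of
new generators is shared by many blocks of frequencies and forces them to
merge, and a bound on the covolumes of sublattices detects the prime.
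It follows that $w(p,N)=(\log N)^{1+o(1)}$ uniformly in $p$, which
determines the exponent in the Littlewood--Gowers problem. We do not
remove the factor $(\log\log N)^2$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}
For a prime $p$ and $\xi\in\F_p$, let $\chi_\xi(x)=\ee^{2\pi i\xi x/p}$.
The Fourier coefficients and the \emph{Wiener norm} of a function $f$
on $\F_p$ are
\[
 \wh f(\xi)=\frac1p\sum_{x\in\F_p}f(x)\overline{\chi_\xi(x)},
 \qquad \norm f_W=\sum_{\xi\in\F_p}|\wh f(\xi)|.
\]
For $1\le N\le p/2$ put
\[
 w(p,N)=\min\{\norm{\one_A}_W:A\subseteq\F_p,\ |A|=N\}.
\]
Larger sets need no separate treatment, because passing to the complement
changes the Wiener norm by at most one.

Littlewood conjectured that the exponential sum of any $N$ distinct
integers has $L^1$ norm $\gg\log N$. This was proved by
Konyagin~\cite{Konyagin} and by McGehee, Pigno and Smith~\cite{MPS}.
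The Littlewood problem modulo a prime asks for the order of $w(p,N)$,
and the expected answer is again $\log N$. The case $N\asymp p$ is known
as the Littlewood--Gowers problem. In that case Green and
Konyagin~\cite{GK} obtained $w(p,N)\ge(\log p)^{1/3-o(1)}$, and
Sanders~\cite{SandersLG} improved this to
\begin{equation}\label{eq:dense}
 w(p,N)\ge(\log p)^{1/2-o(1)}\qquad(N\asymp p).
\end{equation}
At the other extreme, Konyagin and Shkredov~\cite{KS1} proved the
conjectured bound for $N\le\exp((\log p/\log\log p)^{1/3})$. Further
ranges are treated in~\cite{KS2,Schoen}. For sets of arbitrary size,
Sanders's quantitative form of Cohen's idempotent
theorem~\cite{SandersCohen} implies
\begin{equation}\label{eq:general}
 w(p,N)\ge(\log N)^{1/4-o(1)}.
\end{equation}

Our method comes from a different problem in $\F_p$. Hou and
Yang~\cite{HY} showed that a set with no unique sums has
$(\log p)^{2-o(1)}$ elements or more. They compress $n$ points to
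roughly $\sqrt n$ integer coordinates by repeatedly merging blocks of
points, and then find a determinant divisible by $p$. We carry out
such a compression on the Fourier side. It doubles the exponent in
\eqref{eq:dense}, and it applies to sets of every size.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ such that, for every prime $p$ and
every $A\subseteq\F_p$ with $16\le|A|\le p/2$,
\[
 \norm{\one_A}_W\ge c_0\,\frac{\log|A|}{(\log\log|A|)^2}.
\]
\end{theorem}

This replaces the exponents in \eqref{eq:dense} and \eqref{eq:general}
by the best possible one. It falls short of the conjectured order by the
factor $(\log\log|A|)^2$.

\begin{corollary}\label{cor:exponent}
As $N\to\infty$, uniformly over primes $p\ge2N$,
\[
 w(p,N)=(\log N)^{1+o(1)}.
\]
\end{corollary}
\begin{proof}
Theorem~\ref{thm:main} is the lower bound. For $A=\{1,\ldots,N\}$ and
$|\xi|<p/2$, summing a geometric series gives
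$|\wh{\one_A}(\xi)|\le\min\{N/p,1/(2|\xi|)\}$. The frequencies with
$|\xi|\le p/N$ contribute at most $3$ and the others at most
$1+\log N$. Hence $w(p,N)\le4+\log N$.
\end{proof}

\subsection{Outline of the argument}
Let $g=2\cdot\one_A-1$ have Wiener norm about $M$. The critical case is
that $g$ has $n=M^2$ coefficients of size $1/M$. An argument that spends
one generator on each of these frequencies cannot pass the exponent
$1/2$. Our aim is to spend only about $\sqrt n$ generators.

From Hou and Yang we take the following plan. A small batch of
generators, shared by all blocks, need not express any block in terms
of the generators. It is enough that it makes blocks merge with one
another, because a block can double only logarithmically often. All
relations are recorded in a free abelian group, whose determinants are
finally compared with $p$.

In~\cite{HY} the mergers come from additive collisions. Here they come
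from the bound $|g|\le1$. Multiplying a probability density by one factor
of a Riesz product adds a Fourier coefficient to the mean of $g$.
With coefficients of size $1/M$, this can happen only $O(M)$ times.
Afterwards each of the $n$ frequencies either lies near the span of the
chosen ones or has had its coefficient cancelled. Cancellation means
that it has merged with Fourier mass comparable to its own.

There is a second difficulty. The number of rounds may be as large as
$M$, so we cannot rescale all generators after each round. We therefore
give the group of generators a Euclidean metric and contract one
direction at a time. If no contraction is useful, a Gaussian variance
estimate shows that much of the local Fourier mass is far from the
origin, and the merging argument applies. In total we add $O(M\log M)$
generators and lose a factor $\exp(O(M\log^2M))$ in covolume. This yields
\[
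 \log N\ll M\log^2M.
\]

Several other ideas are borrowed. Localizing at a point of intermediate
density and charging each round to the Wiener norm is the scheme of Green
and Konyagin~\cite{GK}. Sanders~\cite{SandersLG} combined it with local
Riesz products. Over $\F_2^n$, large coefficients are added together by
restriction in~\cite{STV,TWXZ}, and Sanyal~\cite{Sanyal} counts merged
cosets to bound the dimension of a sparse spectrum. Removing short
relations by projection is familiar from proofs of Freiman's
theorem~\cite{Bilu}.

\subsection{Organization and notation}
Section~\ref{sec:lattices} sets up the lattices.
Section~\ref{sec:distant} finds the blocks, and
Section~\ref{sec:compression} merges them. Theorem~\ref{thm:main} is
deduced in Section~\ref{sec:lower}. Appendix~\ref{app:start} constructs
the initial lattice. It is the only part that uses the structure theory
of sumsets, and it is unnecessary for dense sets.

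Logarithms are natural and implied constants are absolute. We write
$\E f$ for the mean of $f$ over $\F_p$. A \emph{density} is a nonnegative
function on $\F_p$ of mean one, and its \emph{spectrum} is the support of
its Fourier transform. From now on $A\subseteq\F_p$ is fixed, with
$16\le N=|A|\le p/2$, and we use the following notation.
\[
\begin{array}{c|l}
\text{symbol}&\text{definition}\\ \hline
g&2\cdot\one_A-1\\
q&|\wh g|,\ \text{also regarded as a measure on }\F_p\\
M=4^J&\text{least power of }4\text{ with }M\ge\max\{M_0,\,2\norm{\one_A}_W+1\}\\
L&\log M\\
Q&M^5.
\end{array}
\]
Here $M_0$ is a sufficiently large absolute constant. Thus $|g|=1$,
$\wh g(0)\le0$ and $q(\F_p)\le M$. Since $\norm{\one_A}_W\ge1$, we also
have $M\ll\norm{\one_A}_W$.

\section{Frequency lattices and positive windows}\label{sec:lattices}
\begin{definition}
A \emph{frequency lattice} is a lattice $\Gamma$ spanning a Euclidean
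space $E$, together with a surjective homomorphism
$\phi:\Gamma\to\F_p$. Its rank is denoted by $d$. Its \emph{height} is
\[
 h=\sup_{\Lambda\le\Gamma}\log\frac1{\covol\Lambda},
\]
where each subgroup is measured in its own span and $\covol\{0\}=1$.
For frequencies $\xi,a\in\F_p$ put
\[
 \norm\xi=\min\{|z|:\phi z=\xi\},\qquad
 B(a,r)=\{\xi:\norm{\xi-a}\le r\}.
\]
The lattice is \emph{faithful} if $\ker\phi$ has no nonzero vector of
length at most $Q^8$. It is \emph{balanced} if some density $\mu$ with
spectrum in $B(0,1/M)$ satisfies $\E g\mu\ge0$.
\end{definition}

The function $\norm\cdot$ is symmetric and satisfies the triangle
inequality. In a faithful lattice, $\phi$ is injective on the ball
$|z|\le Q^8/2$, and $\norm{\phi z}=|z|$ on that ball.

\begin{lemma}[Three moves]\label{lem:moves}
Each of the following moves produces a frequency lattice without
increasing any $\norm\xi$. In particular, each preserves balance.
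\begin{enumerate}
\item \emph{Contraction.} Halve one direction of $E$ and fix its
orthogonal complement. The height grows by at most $\log2$.
\item \emph{Adjunction of $a\in\F_p$.} Replace $\Gamma$ by the orthogonal
sum $\Gamma\oplus\Z e$, where $|e|=1$ and $\phi e=a$. The height does not
grow.
\item \emph{Projection.} If $\Gamma$ is not faithful and $p>Q^8\ee^h$, then
the rank can be lowered by one while the height grows by at most
$8\log Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
A contraction reduces volumes in every subspace by a factor of at most
two. For an adjunction, let $\Lambda\le\Gamma\oplus\Z e$. Either
$\Lambda\le\Gamma$, or $\Lambda$ is generated by $\Lambda\cap\Gamma$ and
one vector at distance at least one from $E$. In both cases
$\covol\Lambda\ge\covol(\Lambda\cap\Gamma)$.

For a projection, take a nonzero $z\in\ker\phi$ with $|z|\le Q^8$. Write
$z=kz_0$ with $k\ge1$ and $z_0$ primitive in $\Gamma$. Since
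$|z_0|\ge\ee^{-h}$, we have $k<p$. As $p$ is prime, $\phi z_0=0$.
Therefore $\phi$ descends to the orthogonal projection of $\Gamma$ onto
$z_0^\perp$, which is a lattice isomorphic to $\Gamma/\Z z_0$. The
preimage in $\Gamma$ of a subgroup $\Lambda$ of this lattice has covolume
$|z_0|\covol\Lambda$. Hence $\covol\Lambda\ge Q^{-8}\ee^{-h}$.
\end{proof}

Let $\T=E/2\pi\Gamma^*$ be the torus dual to $\Gamma$, with its Haar
probability measure. Every character of $\Gamma$ has the form
$z\mapsto\ee^{i\ip zt}$ with $t\in\T$. A \emph{kernel} is a real, even,
positive-definite function $K$ on $E$ such that $K(0)=1$ and $K(z)=0$
for $|z|\ge Q^7$.

For $R\le Q^7$, let $D$ be the ball of radius $R/2$ about the origin of
$E$. Our basic kernel is
\[
 \omega_R(z)=\frac{\vol(D\cap(D+z))}{\vol D}.
\]
It vanishes for $|z|\ge R$. For $|z|<R$ the intersection contains a ball
of radius $(R-|z|)/2$, so $\omega_R(z)\ge(1-|z|/R)^d$. Consequently
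\begin{equation}\label{eq:lipschitz}
 |\omega_R(z)-\omega_R(z')|\le1-\omega_R(z-z')\le\frac{d\,|z-z'|}R.
\end{equation}

For a kernel $K$, a frequency $a$ and $t\in\T$, define the \emph{window}
and the \emph{local coefficient}
\[
 \mu_{K,t}=\sum_{z\in\Gamma}K(z)\ee^{-i\ip zt}\chi_{\phi z},
 \qquad
 F_{K,a}(t)=\sum_{z\in\Gamma}K(z)\wh g(a+\phi z)\ee^{i\ip zt}.
\]

\begin{lemma}[Windows]\label{lem:window}
If $\Gamma$ is faithful, then $\mu_{K,t}$ is a density and
$F_{K,a}(t)=\wh{g\mu_{K,t}}(a)$. In particular $|F_{K,a}|\le1$, and
$F_{K,0}$ is real.
\end{lemma}
\begin{proof}
A finitely supported positive-definite function on $\Gamma$ has a
nonnegative sum against every character, so $\mu_{K,t}\ge0$. By
faithfulness, only $z=0$ contributes to the mean. To obtain the formula,
expand $\mu_{K,t}$ and replace $z$ by $-z$.
\end{proof}

We also need a substitute for Parseval's identity on part of the torus.
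A \emph{cutoff} is a trigonometric polynomial
\[
 \Psi(t)=\sum_{z\in\Gamma,\ |z|\le Q}\psi_z\ee^{i\ip zt},
 \qquad\sum_z|\psi_z|^2=1.
\]
Its \emph{spectral measure} on $\F_p$ is
\[
 \sigma(\xi)=|\gamma(\xi)|^2,\qquad\text{where}\quad
 \gamma(\xi)=\sum_z\psi_z\wh g(\xi-\phi z).
\]

\begin{lemma}[Local Parseval estimate]\label{lem:parseval}
Let $\Gamma$ be faithful and let $\Psi$ be a cutoff.
\begin{enumerate}
\item The spectral measure $\sigma$ is a probability measure.
\item If the kernel $K$ is $\ell$-Lipschitz, then for every $a\in\F_p$,
\[
 \left|\,\norm{F_{K,a}\Psi}_{L^2(\T)}
 -\Bigl(\sum_{y\in\Gamma}K(y)^2\sigma(a+\phi y)\Bigr)^{1/2}\right|
 \le\ell MQ.
\]
\item The set $S=\{a:\sigma(B(a,2Q))<(4M)^{-2}\}$ satisfies
$\sigma(S)\le1/4$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\psi=\sum_z\psi_z\chi_{\phi z}$. Then $\gamma=\wh{g\psi}$. Since
$|g|=1$ and the frequencies of $\psi$ are distinct, the total mass of
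$\sigma$ is $\E|\psi|^2=1$.

The coefficient of $F_{K,a}\Psi$ at $y\in\Gamma$ differs from
$K(y)\gamma(a+\phi y)$ by
\[
 \sum_z\wh g(a+\phi z)\bigl(K(z)-K(y)\bigr)\psi_{y-z}.
\]
For fixed $z$, the sequence $y\mapsto(K(z)-K(y))\psi_{y-z}$ has
$\ell^2$ norm at most $\ell Q$, and it vanishes if $|z|>2Q^7$. The
frequencies $a+\phi z$ with $|z|\le2Q^7$ are distinct. Thus (2) follows
from Minkowski's inequality and $q(\F_p)\le M$.

For (3), expand one factor $\gamma$ and apply Cauchy--Schwarz in $z$:
\[
 \sigma(S)=\sum_b\wh g(b)\sum_z\psi_z
 \overline{\gamma(b+\phi z)}\one_S(b+\phi z)
 \le\sum_bq(b)\,\sigma(S\cap B(b,Q))^{1/2}.
\]
If $B(b,Q)$ contains some $a\in S$, then it lies in $B(a,2Q)$. Each
square root is therefore at most $1/(4M)$.
\end{proof}

\section{Diffuse lattices and distant blocks}\label{sec:distant}
A faithful lattice is \emph{diffuse} if every unit vector $v\in E$
satisfies
\begin{equation}\label{eq:diffuse}
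 \sum_{z\in\Gamma,\ |z|\le Q^7}q(\phi z)\frac{\ip zv^2}{1+|z|^2}
 \le\frac{10^{-5}}L.
\end{equation}
When this fails, a contraction will make progress. Throughout this
section $\Gamma$ is faithful, balanced and diffuse, and $d\le M^2$.

\begin{lemma}[Little mass near the origin]\label{lem:origin}
There is a cutoff whose spectral measure satisfies
$\sigma(B(0,Q^6))\le1/4$.
\end{lemma}
\begin{proof}
Put $K=\omega_{Q^7}$ and $F=F_{K,0}$. Let $Z$ be a standard Gaussian
vector in $E$. For $0\le s\le1$ define
\[
 H_s(t)=\E_ZF(t+\sqrt s\,Z)
 =\sum_zK(z)\wh g(\phi z)\ee^{-s|z|^2/2}\ee^{i\ip zt}.
\]
By Lemma~\ref{lem:window}, each $H_s$ takes values in $[-1,1]$.

\medskip\noindent\emph{An intermediate value.}
The mean of $H_1$ over $\T$ is $\wh g(0)\le0$. Let $\mu$ be a density
witnessing balance. For $x\in\F_p$, let $t_x\in\T$ represent the character
$z\mapsto\chi_{\phi z}(x)$. Then
\[
 \E_x\,\mu(x)H_1(t_x)
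 =\sum_{|z|\le1/M}K(z)\ee^{-|z|^2/2}\wh g(\phi z)\wh\mu(-\phi z).
\]
Without the factor $K(z)\ee^{-|z|^2/2}$, this sum would be
$\E g\mu\ge0$. That factor is within $M^{-2}$ of one, so
$\max H_1\ge-1/M$. Since $\T$ is connected, some $t_0$ satisfies
$|H_1(t_0)|\le1/10$.

\medskip\noindent\emph{A variance bound independent of the rank.}
For $0<s\le1$ we have
$(1+|z|^2)\ee^{-s|z|^2/2}\le2\min\{Q^{14},1/s\}$ on the support of $K$.
Hence \eqref{eq:diffuse} gives, everywhere and in every unit direction,
\[
 |\partial_v^2H_s|\le\frac{2\cdot10^{-5}}L\min\{Q^{14},1/s\}.
\]
We now use Landau's inequality: if $f:\R\to[-1,1]$ and $|f''|\le b$, then
$|f'|^2\le2b$. Indeed, Taylor's formula gives $|f'|\le1/u+bu/2$ for all
$u>0$. Applied on every line, it shows that
\[
 |\nabla H_s|^2\le\frac{4\cdot10^{-5}}L\min\{Q^{14},1/s\}.
\]
By the heat equation, the derivative of $\E_ZH_s(t_0+\sqrt{1-s}\,Z)^2$
in $s$ equals $-\E_Z|\nabla H_s(t_0+\sqrt{1-s}\,Z)|^2$. Integrating,
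\[
 \E_ZF(t_0+Z)^2\le H_1(t_0)^2+\frac{4\cdot10^{-5}}L(1+70L)\le\frac1{50}.
\]

\medskip\noindent\emph{Passage to a cutoff.}
Let $\Omega(t)=\sum_z\omega_Q(z)\ee^{i\ip zt}$. The Fourier coefficients
of $F^2$ have $\ell^1$ norm at most $M^2$, and
$(1-\omega_Q(z))\ee^{-|z|^2/2}\le d/Q$. Therefore
\[
 \E_Z(F^2*\Omega)(t_0+Z)\le\frac1{50}+\frac{M^2d}Q\le\frac1{36}.
\]
Choose $t_1$ such that $\int_\T F(t)^2\Omega(t-t_1)\,dt\le1/36$. If $D$ is
the ball of radius $Q/2$, expanding the square gives
\[
 \Omega(t)=\frac1{\vol D}\int_{E/\Gamma}
 \Bigl|\sum_{z\in\Gamma\cap(y+D)}\ee^{i\ip zt}\Bigr|^2dy,
\]
where $dy$ is Lebesgue measure. Each nonempty set $\Gamma\cap(y+D)$ has
diameter at most $Q$. Translating it to contain the origin does not change
the modulus of the sum. Since $\int_\T\Omega=1$, the function
$\Omega(t-t_1)$ is thus an average of functions $|\Psi(t)|^2$ with
$\Psi$ a cutoff. One of these cutoffs has $\norm{F\Psi}_{L^2(\T)}\le1/6$.

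By \eqref{eq:lipschitz}, $K(z)\ge1-M^{-3}$ for $|z|\le Q^6$.
Lemma~\ref{lem:parseval}(2) now gives
$(1-M^{-3})\,\sigma(B(0,Q^6))^{1/2}\le1/6+M^{-2}$, and the lemma follows.
\end{proof}

Frequencies need not fall into well-separated clusters. We therefore
describe blocks by weights $\nu(a)$ on their centres. Disjointness is
replaced by the overlap bound \eqref{eq:overlap}.

\begin{lemma}[Weighted blocks]\label{lem:blocks}
There are a density $\mu$ with spectrum in $B(0,Q^3)$ and weights
$\nu:\F_p\to[0,\infty)$, vanishing on $B(0,Q^6)$, with the following
properties. If $\kappa=|\wh\mu|$ and $c=|\wh{g\mu}|$, then
\begin{align}
 \sum_a\nu(a)\kappa(b-a)&\le1\qquad(b\in\F_p),\label{eq:overlap}\\
 \sum_a\nu(a)c(a)^2&\ge2^{-8}.\label{eq:mass}
\end{align}
\end{lemma}
\begin{proof}
Take $\Psi$ and $\sigma$ from Lemma~\ref{lem:origin}, and put
\[
 X=\{a:\norm a>Q^6,\ \sigma(B(a,2Q))\ge(4M)^{-2}\},
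 \qquad \sigma_r(a)=\sum_\xi\sigma(\xi)\ee^{-\norm{\xi-a}/r}.
\]
Lemma~\ref{lem:parseval} gives $\sigma(X)\ge1/2$. For $a\in X$ and
$r\ge Q^2$ we have $(5M)^{-2}\le\sigma_r(a)\le1$.

\medskip\noindent\emph{Choice of scale.}
Consider the $J$ scales $r=4^jQ^2$ with $0\le j<J$. For $a\in X$ the
product of the ratios $\sigma_r(a)/\sigma_{4r}(a)$ telescopes and is at
least $M^{-3}$. Their arithmetic mean is therefore at least
$M^{-3/J}=2^{-6}$. Thus, for one of these scales, the weights
\[
 \nu(a)=\frac{\one_X(a)\sigma(a)}{\sigma_{4r}(a)}
 \qquad\text{satisfy}\qquad\sum_a\nu(a)\sigma_r(a)\ge2^{-7}.
\]
The triangle inequality gives
$\sigma_{4r}(a)\ge\ee^{-\norm{b-a}/(4r)}\sigma_{4r}(b)$. Hence, for every $b$,
\begin{equation}\label{eq:soft-overlap}
 \sum_a\nu(a)\ee^{-\norm{b-a}/(2r)}
 \le\frac1{\sigma_{4r}(b)}\sum_a\sigma(a)\ee^{-\norm{b-a}/(4r)}=1.
\end{equation}

\medskip\noindent\emph{Choice of window.}
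Let $K(z)=\ee^{-|z|/(2r)}\omega_{Q^3}(z)$. The first factor is the
characteristic function of a Cauchy distribution on $E$, so $K$ is a
kernel. It is $Q^{-2}$-Lipschitz by \eqref{eq:lipschitz}. The function
$\kappa=|\wh{\mu_{K,t}}|$ does not depend on $t$: it equals $K(z)$ at
$\phi z$ for $|z|\le Q^3$, and it vanishes elsewhere. Since $r\le MQ^2$,
\begin{equation}\label{eq:kappa}
 0\le\ee^{-\norm\xi/(2r)}-\kappa(\xi)
 \le\ee^{-\norm\xi/(2r)}\frac{d\norm\xi}{Q^3}\le\frac{dr}{Q^3}\le M^{-2}.
\end{equation}
By Lemma~\ref{lem:parseval}(2) and \eqref{eq:kappa}, every $a\in X$ satisfies
\[
 \norm{F_{K,a}\Psi}_{L^2(\T)}\ge\sigma_r(a)^{1/2}-2M^{-2}
 \ge\bigl(\sigma_r(a)/2\bigr)^{1/2}.
\]
Square this and sum with weights $\nu(a)$. Since $|\Psi|^2$ is a
probability density on $\T$, some $t$ satisfies
$\sum_a\nu(a)|F_{K,a}(t)|^2\ge2^{-8}$. Take $\mu=\mu_{K,t}$. Then
\eqref{eq:mass} follows from Lemma~\ref{lem:window}, and
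\eqref{eq:overlap} follows from \eqref{eq:soft-overlap} and
\eqref{eq:kappa}.
\end{proof}

The function $\kappa$ is even and at most one, and
\begin{equation}\label{eq:c-bound}
 c(a)\le\sum_bq(b)\kappa(b-a)\le q(B(a,Q^3)).
\end{equation}
Together with \eqref{eq:overlap}, this shows that every $Y\subseteq\F_p$
satisfies
\begin{equation}\label{eq:charge}
 \sum_{a\in Y}\nu(a)c(a)\le q\bigl(Y+B(0,Q^3)\bigr)\le M.
\end{equation}

\section{Shared generators and merging blocks}\label{sec:compression}
In the next two lemmas we keep the hypotheses of
Section~\ref{sec:distant} and the objects $\mu,\nu,\kappa,c$ of
Lemma~\ref{lem:blocks}. For a list $a_1,\ldots,a_n\in\F_p$ and
$\eps\in\{-1,0,1\}^n$, write
\[
 \lambda_\eps=\sum_l\eps_la_l,\qquad|\eps|=\sum_l|\eps_l|.
\]
The list is \emph{dissociated} if $\norm{\lambda_\eps}>Q^5$ whenever
$\eps\ne0$. A frequency $a$ is \emph{absorbed} if
$\norm{a-\lambda_\eps}\le Q^5$ for some $\eps$. Appending a frequency that
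is not absorbed keeps a list dissociated.

A \emph{Riesz product} on the list is a function
\[
 \Pi=\prod_{l=1}^n\bigl(1+\re\zeta_l\chi_{a_l}\bigr),\qquad|\zeta_l|=1.
\]
In its expansion, the term indexed by $\eps$ is $\chi_{\lambda_\eps}$
times a coefficient of modulus $2^{-|\eps|}$. If the list is dissociated,
then multiplying a density with spectrum in $B(0,Q^5)$ by $\Pi$ gives
another density.

\begin{lemma}[Shared generators]\label{lem:shared}
There are a dissociated list $a_1,\ldots,a_n$, a Riesz product $\Pi$ on
it, and a subset $Y$ of the support of $\nu$ such that
\begin{equation}\label{eq:shared}
 \sum_{a\in Y}\nu(a)c(a)\ge2^{-13}(n+1).
\end{equation}
Every $a\in Y$ has $c(a)\ge M^{-2}$. Moreover, every $a\in Y$ is absorbed
or satisfies $|\wh{g\mu\Pi}(a)|<c(a)/2$.
\end{lemma}
\begin{proof}
Start with the empty list and $\Pi=1$, and proceed in stages
$j=1,2,\ldots$. During stage $j$, as long as some frequency $a$ that is not
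absorbed has $|\wh{g\mu\Pi}(a)|\ge2^{-j}$, append it. Choose the phase of
the new factor so that $\E g\mu\Pi$ increases by $|\wh{g\mu\Pi}(a)|$.

Let $n_j$ be the length of the list after stage $j$, with $n_0=0$.
Since $\mu\Pi$ is always a density, $\E g\mu\Pi$ stays in $[-1,1]$. Thus
every stage terminates and $\sum_j2^{-j}(n_j-n_{j-1})\le2$. Summation by
parts gives
\[
 \sum_{j\ge1}2^{-j}(n_j+1)\le5.
\]

Put $Y_j=\{a:\nu(a)>0,\ c(a)\ge2^{1-j}\}$ and
$m_j=\sum_{a\in Y_j}\nu(a)c(a)$. For $0<x\le1$, the sum of $2^{-j}$ over
those $j\ge1$ with $2^{1-j}\le x$ is at least $x/2$. Hence
$\sum_j2^{-j}m_j\ge2^{-9}$ by \eqref{eq:mass}. Since $m_j\le M$, the terms
with $2^j>M^2$ contribute at most $1/M\le2^{-10}$. Therefore some $j$
with $2^j\le M^2$ satisfies $m_j\ge2^{-13}(n_j+1)$. Take $Y=Y_j$, and take
the list and the product at the end of stage $j$.
\end{proof}

\begin{lemma}[Bounded multiplicity]\label{lem:multiplicity}
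For a dissociated list, $\xi\in\F_p$ and $\rho\le MQ^4$,
\[
 \sum_{\eps:\ \norm{\lambda_\eps-\xi}\le\rho}2^{-|\eps|}\le2.
\]
\end{lemma}
\begin{proof}
Let $\mu^+$ be the window with kernel $\omega_{Q^5}$ and $t=0$. Then
$\wh{\mu^+}\ge0$, and $\wh{\mu^+}\ge1/2$ on $B(0,\rho)$ by
\eqref{eq:lipschitz}. Let $\Pi^+$ be the Riesz product with all phases
equal to one. The density $\mu^+\Pi^+$ has Fourier coefficient
$\sum_\eps2^{-|\eps|}\wh{\mu^+}(\xi-\lambda_\eps)$ at $\xi$, and this is at
most one.
\end{proof}

We measure progress by the \emph{energy} $U+V$ of a frequency lattice.
With $\rho_j=4^jQ^4$ and $\theta_\rho(b)=q(B(b,\rho))$, its two parts are
\begin{align*}
 U&=\sum_bq(b)\log\bigl(1+\min\{\norm b,Q^7\}^2\bigr),\\
 V&=\frac1J\sum_{j=0}^{J-1}\sum_bq(b)
 \log\frac{2M}{M^{-2}+\theta_{\rho_j}(b)}.
\end{align*}
The first falls when frequencies approach the origin. The second falls
when they approach one another. No term of either sum increases under the
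moves of Lemma~\ref{lem:moves}, and
\begin{equation}\label{eq:energy}
 0\le U+V\le75ML.
\end{equation}

\begin{theorem}[Compression step]\label{thm:compression}
Let $\Gamma$ be faithful and balanced, with $d\le M^2$. Then at least one
of the following holds.
\begin{enumerate}
\item One contraction lowers the energy by at least $10^{-6}/L$.
\item For some $n$, adjoining $n$ frequencies lowers the energy by at least
$2^{-23}(n+1)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Primes denote quantities after the move.

\medskip\noindent\emph{Step 1: a useful direction.}
Suppose that a unit vector $v$ violates \eqref{eq:diffuse}, and contract
along it. Then $|z'|^2=|z|^2-\frac34\ip zv^2$, so
\[
 \log(1+|z|^2)-\log(1+|z'|^2)\ge\frac34\cdot\frac{\ip zv^2}{1+|z|^2}.
\]
The frequencies $\phi z$ with $|z|\le Q^7$ are distinct and have
$\norm{\phi z}=|z|$. Summing shows that $U$ falls by at least $10^{-6}/L$.

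We may now assume that $\Gamma$ is diffuse. Apply
Lemma~\ref{lem:shared} and adjoin $a_1,\ldots,a_n$. By \eqref{eq:charge}
and \eqref{eq:shared},
\begin{equation}\label{eq:new-norm}
 \norm{\lambda_\eps}'\le n\le2^{13}M\le Q\qquad\text{for every }\eps.
\end{equation}
Let $Y^0$ consist of the absorbed elements of $Y$, and put
$Y^1=Y\setminus Y^0$. All balls below refer to the old norm.

\medskip\noindent\emph{Step 2: absorbed blocks.}
Let $b\in Y^0+B(0,Q^3)$. Since $\nu$ vanishes on $B(0,Q^6)$, we have
$\norm b\ge Q^6/2$. On the other hand, \eqref{eq:new-norm} gives
$\norm b'\le2Q^5$. The logarithm attached to $b$ in $U$ therefore falls by
at least one. By \eqref{eq:charge},
\begin{equation}\label{eq:U-gain}
 U-U'\ge\sum_{a\in Y^0}\nu(a)c(a).
\end{equation}

\medskip\noindent\emph{Step 3: cancelled blocks acquire new mass.}
For $a\in Y^1$, expanding the Riesz product gives
\begin{equation}\label{eq:cancel}
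 \frac{c(a)}2\le\bigl|\wh{g\mu\Pi}(a)-\wh{g\mu}(a)\bigr|
 \le\sum_{\eps\ne0}2^{-|\eps|}\sum_\xi q(\xi)\kappa(\xi+\lambda_\eps-a).
\end{equation}
Fix $\rho=\rho_j$ and $b\in\F_p$. Define
\begin{align*}
 \Delta_\rho(b)&=\sum_{a\in Y^1\cap B(b,\rho/2)}\nu(a)c(a),\\
 W&=\{\xi:\norm{\xi+\lambda_\eps-b}\le3\rho/4\text{ for some }\eps\ne0\}.
\end{align*}
Sum \eqref{eq:cancel} over $a\in Y^1\cap B(b,\rho/2)$ with weights
$\nu(a)$. A pair $(\xi,\eps)$ contributes only if
$\norm{\xi+\lambda_\eps-b}\le\rho/2+Q^3\le3\rho/4$. For each such pair the
sum over $a$ is at most one, by \eqref{eq:overlap}. For each $\xi$ the
remaining sum over $\eps$ is at most two, by
Lemma~\ref{lem:multiplicity}. Thus $\Delta_\rho(b)\le4q(W)$.

Every $\xi\in W$ has $\norm{\xi-b}>Q^5-\rho>\rho$ because the list is
dissociated. It has $\norm{\xi-b}'\le\rho$ by \eqref{eq:new-norm}. Hence
all of $W$ is new to the ball around $b$, and
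\[
 \theta'_\rho(b)\ge\theta_\rho(b)+\Delta_\rho(b)/4.
\]
Also $\Delta_\rho(b)\le\theta_\rho(b)$ by \eqref{eq:charge}. Since
$\log(1+x)\ge x/2$ on $[0,1]$, we obtain
\begin{equation}\label{eq:point-gain}
 \log\frac{M^{-2}+\theta'_\rho(b)}{M^{-2}+\theta_\rho(b)}
 \ge\frac{\Delta_\rho(b)}{8(M^{-2}+\theta_\rho(b))}.
\end{equation}

\medskip\noindent\emph{Step 4: summing the gains.}
For $a\in Y^1$, \eqref{eq:c-bound} gives
$\theta_{\rho/2}(a)\ge c(a)\ge M^{-2}$. Therefore
$M^{-2}+\theta_\rho(b)\le2\theta_{2\rho}(a)$ whenever $b\in B(a,\rho/2)$.
Multiply \eqref{eq:point-gain} by $q(b)$, sum over $b$ and average over
$j$. This gives
\[
 V-V'\ge\frac1{16}\sum_{a\in Y^1}\nu(a)c(a)\cdot
 \frac1J\sum_{j=0}^{J-1}\frac{\theta_{\rho_j/2}(a)}{\theta_{2\rho_j}(a)}.
\]
As $2\rho_j=\rho_{j+1}/2$, the product of these ratios telescopes and is
at least $M^{-3}$. Their mean is thus at least $2^{-6}$, and
\[
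 V-V'\ge2^{-10}\sum_{a\in Y^1}\nu(a)c(a).
\]
Adding \eqref{eq:U-gain} and using \eqref{eq:shared} proves (2).
\end{proof}

\section{Proof of the lower bound}\label{sec:lower}
The compression needs a balanced lattice to start from.

\begin{lemma}[A balanced lattice]\label{lem:balanced}
There is a balanced frequency lattice of rank $O(ML)$ and height at most
$\log(p/N)+O(ML^2)$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:start} provides a lattice of rank $O(L^6)$ and height at
most $\log(p/N)+O(L^7)$. It comes with a density $\mu$ that has spectrum in
$B(0,M^{O(1)})$ and satisfies $\beta:=\E\one_A\mu\ge M^{-O(1)}$. When
$N\ge p/M$, one can simply take $\Gamma=\Z$ and $\mu=1$.

Suppose that $\beta<1/2$. We have
\[
 \frac\beta2\le\E(\one_A-\beta)\one_A\mu
 =\sum_\xi\wh{\one_A}(\xi)\,\E(\one_A-\beta)\chi_\xi\mu,
\]
so some $\xi$ satisfies $|\E(\one_A-\beta)\chi_\xi\mu|\ge\beta/(2M)$.
For $|\zeta|=1$, the function
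\[
 \mu'=\mu\Bigl(1+\tfrac12\re\zeta(\chi_\xi-\E\chi_\xi\mu)\Bigr)
\]
is a density. A suitable $\zeta$ gives $\E\one_A\mu'\ge(1+1/(4M))\beta$.
Adjoin $\xi$ and replace $\mu$ by $\mu'$. The radius of the spectrum grows
by at most one, and the height does not grow.

After $O(ML)$ such steps we have $\beta\ge1/2$, that is, $\E g\mu\ge0$.
The spectrum still lies in $B(0,M^C)$ for an absolute constant $C$.
Scaling the whole lattice by $M^{-C-1}$ makes it balanced. Since the rank
is $O(ML)$, this adds $O(ML^2)$ to the height.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Begin with the lattice of Lemma~\ref{lem:balanced}, and repeat the
following while $p>Q^8\ee^h$. If the lattice is not faithful, perform a
projection. If it is faithful, apply Theorem~\ref{thm:compression}.
Balance persists and the energy never increases.

\medskip\noindent\emph{Counting the moves.}
By \eqref{eq:energy}, the total number of frequencies adjoined up to any
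time is $O(ML)$. The rank therefore stays below $M^2$, so
Theorem~\ref{thm:compression} remains applicable. Similarly there are
$O(ML^2)$ contractions. Each projection lowers the rank, so there are
$O(ML)$ projections. In particular the procedure stops.

\medskip\noindent\emph{Detecting the prime.}
By Lemma~\ref{lem:moves}, the final height satisfies
\[
 h\le\log(p/N)+O(ML^2).
\]
The procedure stops only when $p\le Q^8\ee^h$. Taking logarithms and
cancelling $\log p$, we find
\[
 \log N\ll M\log^2M.
\]
If $M<\log N$, this gives $M\gg\log N/(\log\log N)^2$. If $M\ge\log N$, the
same bound holds because $\log\log N>1$. Since $M\ll\norm{\one_A}_W$, the
theorem follows.
\end{proof}

One logarithm is lost in \eqref{eq:energy}, because a block may double
about $\log M$ times. The other is the height spent per unit of energy,
both on contractions and on projections. The conjectured order thus
remains open.

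\begin{question}
Is $w(p,N)\gg\log N$ for all primes $p$ and all $N\le p/2$?
\end{question}

\appendix
\section{A starting lattice for sparse sets}\label{app:start}
A \emph{proper progression} of dimension $k$ is a translate of a set
\[
 \{n_1v_1+\cdots+n_kv_k:0\le n_i<N_i\}
\]
in which all the displayed sums are distinct. We use the following
published results. In each of them $S\subseteq\F_p$ is nonempty and
$K\ge2$.
\begin{enumerate}
\item[(a)] (Balog--Szemer\'edi--Gowers; see \cite[Section~2.5]{TV}.) If
$s_1+s_2=s_3+s_4$ has at least $|S|^3/K$ solutions in $S$, then some
$S'\subseteq S$ has $|S'|\ge K^{-O(1)}|S|$ and $|S'+S'|\le K^{O(1)}|S'|$.
\item[(b)] (Pl\"unnecke--Ruzsa; see \cite[Section~6.5]{TV}.) If
$|S+S|\le K|S|$, then $|3S-2S|\le K^5|S|$.
\item[(c)] (Sanders \cite[Theorem~1.1]{SandersBR}.) If $|S+S|\le K|S|$,
then $2S-2S$ contains a proper progression of dimension $O(\log^6K)$ and
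size at least $\exp(-O(\log^7K))|S|$.
\end{enumerate}
Sanders states (c) for coset progressions. The only nonzero subgroup of
$\F_p$ is itself a proper progression of dimension one, so the form above
follows.

\begin{lemma}\label{lem:start}
There is a frequency lattice of rank $O(L^6)$ and height at most
$\log(p/N)+O(L^7)$, together with a density $\mu$ whose spectrum lies in
$B(0,M^{O(1)})$ and which satisfies $\E\one_A\mu\ge M^{-O(1)}$.
\end{lemma}
\begin{proof}
\emph{Step 1: a progression on which $A$ is dense.}
H\"older's inequality gives
\[
 \frac Np=\sum_\xi|\wh{\one_A}(\xi)|^2
 \le M^{2/3}\Bigl(\sum_\xi|\wh{\one_A}(\xi)|^4\Bigr)^{1/3}.
\]
Thus $A$ has at least $N^3/M^2$ additive quadruples. Take $A'\subseteq A$
from (a), and then a proper progression $P\subseteq2A'-2A'$ from (c). It
has dimension $k=O(L^6)$ and size at least $\exp(-O(L^7))N$.

The numbers $|A'\cap(x+P)|$ sum to $|A'||P|$ and vanish unless
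$x\in3A'-2A'$. By (b), we may translate $P$ so that
\[
 \beta:=|A\cap P|/|P|\ge M^{-O(1)}.
\]
Let $N_i$ be the side lengths of $P$, and represent its steps by a vector
$v\in\Z^k$. We may assume that $v\not\equiv0\pmod p$. If $P$ is a single
point, take $k=N_1=v_1=1$.

\medskip\noindent\emph{Step 2: the lattice and its height.}
Equip $\R^k$ with the norm $|y|^2=\sum_iN_i^2y_i^2$, and put
\[
 \Gamma=\Z^k+\Z\,\frac vp,\qquad
 \phi\Bigl(m+\xi\,\frac vp\Bigr)=\xi\bmod p.
\]
Then $\covol\Gamma=|P|/p$ and
$\norm\xi^2=\sum_iN_i^2\norm{\xi v_i/p}_{\R/\Z}^2$.

The dual lattice $\Gamma^*$ consists of the vectors $n\in\Z^k$ with
$n\cdot v\equiv0\pmod p$, with squared length $\sum_in_i^2/N_i^2$. Since
$P$ is proper, its nonzero vectors have length at least one. By
Minkowski's first theorem, each subgroup of $\Gamma^*$ has covolume at
least $k^{-k/2}$. A primitive subgroup $\Lambda\le\Gamma$ satisfies
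\[
 \covol\Lambda=\covol\Gamma\cdot\covol(\Gamma^*\cap\Lambda^\perp),
\]
and passing to a subgroup of finite index only increases the covolume.
Hence $h\le\log(p/|P|)+k\log k\le\log(p/N)+O(L^7)$.

\medskip\noindent\emph{Step 3: the density.}
Put $R=16k^{3/2}/\beta=M^{O(1)}$. If $\norm\xi>R$, then $\xi$ belongs to one
of the sets
\[
 S_i=\bigl\{\xi:\norm{\xi v_i/p}_{\R/\Z}>R/(\sqrt k\,N_i)\bigr\}.
\]
Suppose that $S_i$ is nonempty. Then $T=\lceil\sqrt k\,N_i/R\rceil$ is at
most $2\sqrt k\,N_i/R$. For $\xi\in S_i$, the mean of $\chi_\xi(nv_i)$ over
$1\le n\le T$ has modulus at most $1/2$. The mean of
$|\chi_\xi(nv_i)-1|^2$ is therefore at least one. Writing
$\norm f_2^2=\E|f|^2$, Parseval's identity gives
\[
 \sum_{\xi\in S_i}|\wh{\one_P}(\xi)|^2
 \le\max_{1\le n\le T}\norm{\one_{P+nv_i}-\one_P}_2^2
 \le\frac{2T}{N_i}\norm{\one_P}_2^2\le\frac\beta{4k}\norm{\one_P}_2^2.
\]
Let $f=\sum_{\norm\xi\le R}\wh{\one_P}(\xi)\chi_\xi$. Summing over $i$ shows
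that $\norm{\one_P-f}_2\le\frac12\sqrt\beta\,\norm{\one_P}_2$. Since
$\norm{\one_A\one_P}_2=\sqrt\beta\,\norm{\one_P}_2$, it follows that
\[
 \norm{\one_Af}_2\ge\tfrac12\sqrt\beta\,\norm{\one_P}_2
 \ge\tfrac12\sqrt\beta\,\norm f_2.
\]
The density $\mu=|f|^2/\norm f_2^2$ has spectrum in $B(0,2R)$ and satisfies
$\E\one_A\mu\ge\beta/4$.
\end{proof}

\end{document}
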